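\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Bands and gaps for water waves]{Bands and gaps for linearized water waves\\ over an arbitrary periodic bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linear water waves over a periodic bottom are governed by the spectrum of the Dirichlet -- Neumann operator of the fluid at rest. We show that in two dimensions this spectrum has the structure of the spectrum of Hill's operator. No smallness or regularity of the bottom is assumed, and overhangs are allowed. The Bloch eigenvalues are simple and strictly monotone between the centre and the edge of the Brillouin zone, the bands do not overlap, and their endpoints are the periodic and antiperiodic eigenvalues. The spectrum is purely absolutely continuous, of multiplicity two. This proves a conjecture of Craig, Gazeau, Lacave and Sulem. For a generic profile $b=\varepsilon\beta$, we prove that all gaps are open at every amplitude $\varepsilon\neq0$ for which the bottom stays below the surface. This settles a problem of Lacave, M\'enard and Sulem. The main tool is Bieberbach's inequality for univalent functions. It also shows that the sloshing eigenvalues of a simply connected planar container are simple.
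\end{abstract}

\maketitle

\section{Introduction}

A periodic seabed, such as a field of sandbars, transmits surface waves in some ranges of frequency and reflects them in others. To locate these ranges, consider a two-dimensional fluid which at rest occupies the domain
\[
 \mathcal S(b)=\{(x,y):\ x\in\R,\ -h+b(x)<y<0\},
\]
where $b<h$ is $2\pi$-periodic. In the linear approximation the surface elevation $\eta$ satisfies
\[
 \partial_t^2\eta+g\,G[b]\eta=0 .
\]
Here $g$ is the acceleration of gravity and $G[b]$ is the Dirichlet -- Neumann operator. It maps $f$ to $\partial_y\varphi|_{y=0}$, where $\varphi$ is harmonic in $\mathcal S(b)$, equals $f$ on the surface, and has zero normal derivative on the bottom. Bloch theory reduces the study of $G[b]$ on $L^2(\R)$ to the problems
\begin{equation}\label{bloch}
 G[b]\Phi=\Lambda\Phi,\qquad \Phi(x+2\pi)=e^{2\pi i\theta}\Phi(x),
\end{equation}
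with eigenvalues $\Lambda_0(\theta)\le\Lambda_1(\theta)\le\cdots$. The spectrum is the union of the bands $[\Lambda_n^-,\Lambda_n^+]$, which are the ranges of the functions $\Lambda_n$.

The rigorous theory of these bands has been perturbative. Chiad\`o Piat, Nazarov and Ruotsalainen \cite{CNR13} opened finitely many gaps with a small corrugation. Craig, Gazeau, Lacave and Sulem \cite{CGLS} proved, for $b$ small in $C^1$, that the eigenvalues are simple and analytic when $\theta$ stays away from $0$ and $\pm\frac12$, and they gave a method to compute the gaps. They conjectured that $\Lambda_n^+\le\Lambda_{n+1}^-$ for large $b$ as well. They also left open whether the band edges are the $4\pi$-periodic eigenvalues, as they are for Hill's operator. The most complete results known to us are those of Lacave, M\'enard and Sulem \cite{LMS}. For $b=\varepsilon\beta$ with $\beta\in C^2$, they show that the spectrum in $[0,M]$ is absolutely continuous when $\varepsilon$ is below a threshold depending on $M$, and they construct gaps of order $\varepsilon$ and $\varepsilon^2$. They state the opening of infinitely many gaps as an open problem. For bottoms of large amplitude, Ruban \cite{Ru} and Yu and Howard \cite{YH} computed the bands numerically by conformal mapping. Haus and Pasquali \cite{HP} recently proved that, for a generic bottom of any size, finitely many periodic eigenvalues of a related gravity-capillary operator are simple.

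The purpose of this article is to describe the band structure for every periodic bottom. Although $G[b]$ is nonlocal, we show that it has a discriminant. This is a real analytic function $\Delta$ such that the eigenvalues of \eqref{bloch}, with their multiplicities, are the roots of
\[
 \Delta(\Lambda)=2\cos2\pi\theta .
\]
It follows that each $\Lambda_n$ is simple and strictly monotone on $(0,\frac12)$, and that
\begin{equation}\label{order}
 0=\Lambda_0(0)<\Lambda_0(\tfrac12)\le\Lambda_1(\tfrac12)<\Lambda_1(0)\le\Lambda_2(0)<\Lambda_2(\tfrac12)\le\cdots .
\end{equation}
This answers both questions of \cite{CGLS}, and it gives absolute continuity of the whole spectrum (Theorem \ref{thm1}). The bottom need not be continuous, bounded, or a graph. The result is specific to two dimensions: in a three-dimensional channel, gaps can open away from the Bragg resonances \cite{CNR18}.

We then turn to the gaps (Theorem \ref{thm2}). For generic $\beta$, all of them are open for every admissible $\varepsilon\ne0$. For every $\beta$ that is not a trigonometric polynomial, infinitely many are open for all but countably many $\varepsilon$. Some restriction on the bottom is needed for all gaps to open, since we exhibit analytic bottoms of minimal period $2\pi$ whose odd gaps are all open and whose even gaps are all closed. We do not decide whether every nonflat bottom has an open gap, which would be the analog of Borg's theorem.

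The proof starts, as in \cite{Ru,YH}, from a conformal map onto a strip of some depth $H$. The bottom then enters only through a weight $w$ on the surface, and Bieberbach's inequality gives $|w'/w|<\pi/H$. This is exactly what is needed to exclude Bloch waves with decay rate $\pi/2H$. The evanescent modes can therefore never meet the single pair of modes that propagates. The use of complex Bloch parameters goes back to Thomas \cite{Th}. Integral identities, also in conformal variables, are a classical way to prove uniqueness for water waves under geometric conditions \cite{KMV,Ku}. The new point here is that univalence alone supplies the required sign. In Section \ref{sec-slosh} we apply the same idea to a closed basin.

\section{The Dirichlet -- Neumann operator}

We write $z=x+iy$, $\T=\R/2\pi\Z$, and $D$ for $-i$ times the horizontal derivative.

\subsection{Conformal representation}

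\begin{definition}
A \emph{periodic layer} is a simply connected domain $\Omega\subsetneq\{y<0\}$ that satisfies $\Omega+2\pi=\Omega$ and contains a strip $\{-c_0<y<0\}$ with $c_0>0$.
\end{definition}

The domain $\mathcal S(b)$ is a periodic layer for every continuous periodic $b<h$. Steps, overhangs and thin barriers attached to the bottom are also allowed. The operator $G$ of a periodic layer is the self-adjoint operator on $L^2(\R)$ associated with the form
\[
 q[f]=\inf\Big\{\int_\Omega|\nabla\varphi|^2:\ \varphi\in H^1_{loc}(\Omega),\ \varphi|_{y=0}=f\Big\}.
\]
For $\Omega=\mathcal S(b)$ with $b\in C^1$, this is the variational definition of $G[b]$. The Bloch fiber $G_\theta$ is defined in the same way, using functions that satisfy $\varphi(z+2\pi)=e^{2\pi i\theta}\varphi(z)$ and integrating over one period.

We use Bieberbach's theorem in the following form \cite[Theorem 2.2]{Du}. If $F$ is holomorphic and injective in the unit disc, then
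\begin{equation}\label{bieb}
 |F''(0)|\le4|F'(0)|,
\end{equation}
and equality holds only if the image of $F$ is the complement of a ray.

Let $\widetilde\Omega$ be the union of $\Omega$, the real axis, and the mirror image of $\Omega$.

\begin{proposition}\label{prop-conf}
There are $H>0$ and a conformal map $Z$ of the strip $\{|\Im\zeta|<H\}$ onto $\widetilde\Omega$ such that $Z(\bar\zeta)=\overline{Z(\zeta)}$ and $Z(\zeta+2\pi)=Z(\zeta)+2\pi$. The function $w=Z'|_\R$ is positive, analytic and $2\pi$-periodic, and
\begin{equation}\label{koebe}
 |w'(s)|<\frac{\pi}{H}\,w(s)\qquad\text{for all }s\in\R .
\end{equation}
Set $m(k)=k\tanh(Hk)$. Then $G$ is unitarily equivalent to $w^{-1}m(D)$ on $L^2(\R,w\,ds)$, and $G_\theta$ to $w^{-1}m(D+\theta)$ on $L^2(\T,w\,ds)$. Both operators have domain $H^1$.
\end{proposition}

\begin{proof}
The domain $\widetilde\Omega$ is simply connected and is not the whole plane. Let $Z_1$ map $\{|\Im\zeta|<1\}$ conformally onto it, with $Z_1(0)=0$ and $Z_1'(0)>0$. By uniqueness, $Z_1$ commutes with complex conjugation. Hence it maps $\R$ increasingly onto $\R$, and the lower half of the strip onto $\Omega$. The automorphism $Z_1^{-1}(Z_1+2\pi)$ of the strip sends $0$ to some $L>0$ with positive derivative, so it is the translation by $L$. Take $H=2\pi/L$ and $Z(\zeta)=Z_1(\zeta/H)$.

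For real $s$, the function $F(u)=Z\big(s+\frac{4H}{\pi}\artanh u\big)$ maps the unit disc conformally onto $\widetilde\Omega$, and
\[
 \frac{F''(0)}{F'(0)}=\frac{4H}{\pi}\,\frac{w'(s)}{w(s)} .
\]
The complement of a ray is not invariant under translation by $2\pi$. Thus \eqref{bieb} is strict, which is \eqref{koebe}.

Finally, $f\mapsto u=f\circ Z$ is unitary from $L^2(dx)$ to $L^2(w\,ds)$ and commutes with translation by $2\pi$. The Dirichlet integral is conformally invariant, so $q[f]$ equals the form $\int\bar u\,m(D)u\,ds$ of the flat layer of depth $H$. The same holds over one period, where we conjugate by $e^{i\theta s}$.
\end{proof}

The number $H$ is the conformal mean depth of Constantin and Varvaruca \cite{CV}, whose construction we have followed. The proposition shows that $G_\theta\ge0$ has compact resolvent and that $\Lambda_0(0)=0$. The eigenvalues $\Lambda_n(\theta)$ are continuous by the min-max principle, and they are even and $1$-periodic in $\theta$.

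We also need complex values of the Bloch parameter. Write $\zeta=s+it$. For $\lambda\in\R$, a \emph{Bloch wave with exponent $k\in\C$} is a nonzero harmonic function $U$, smooth on $\{-H\le t\le0\}$, such that
\begin{equation}\label{wave}
 U_t|_{t=-H}=0,\qquad (U_t-\lambda wU)|_{t=0}=0,\qquad U(\zeta+2\pi)=e^{2\pi ik}U(\zeta).
\end{equation}
The corresponding velocity potential in $\Omega$ is $U\circ Z^{-1}$.

\subsection{Floquet theory}

Our main result is the following.

\begin{theorem}\label{thm1}
Let $\Omega$ be any periodic layer. There is a real analytic function $\Delta:\R\to\R$, with $\Delta(0)=2$ and $|\Delta|<2\cosh(\pi^2/H)$, such that the following statements hold.
\begin{enumerate}
\item[(i)] For $\lambda\in\R$ and $|\Im k|\le\pi/2H$, a Bloch wave with exponent $k$ exists if and only if $\Delta(\lambda)=2\cos2\pi k$. For real $\theta$, the multiplicity of $\lambda$ as an eigenvalue of $G_\theta$ is its order as a zero of $\Delta-2\cos2\pi\theta$.
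\item[(ii)] For $0<\theta<\frac12$ and all $n\ge0$, the eigenvalue $\Lambda_n(\theta)$ is simple and analytic in $\theta$, and $(-1)^n\Lambda_n'(\theta)>0$.
\item[(iii)] The inequalities \eqref{order} hold. In particular $\Lambda_n^-<\Lambda_n^+\le\Lambda_{n+1}^-$, and the band edges are exactly the eigenvalues of $G_0$ and $G_{1/2}$.
\item[(iv)] At an edge of an open gap, the band function has nonzero second derivative. At a closed gap, the two band functions meet with nonzero one-sided slopes.
\item[(v)] The spectrum of $G$ is purely absolutely continuous, of multiplicity two.
\end{enumerate}
\end{theorem}

By (iii), the $n$th gap has length
\[
 \gamma_n=\Lambda_n(\theta_n)-\Lambda_{n-1}(\theta_n)\ge0,\qquad n\ge1,
\]
where $\theta_n=\frac12$ for odd $n$ and $\theta_n=0$ for even $n$. To describe its dependence on the bottom, fix $h>0$ and return to the domains $\mathcal S(b)$, with $b$ in the open convex set
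\[
 \mathcal B=\{b\in C^1(\T;\R):\ \max b<h\}.
\]
For a real profile $\beta\in C^1(\T)$ with Fourier coefficients $\beta_n$, let $I_\beta$ be the interval of all $\varepsilon\in\R$ such that $\varepsilon\beta\in\mathcal B$.

\begin{theorem}\label{thm2}
\begin{enumerate}
\item[(i)] Each eigenvalue $\Lambda_n$, and the corresponding eigenprojection of $e^{-i\theta x}G_\theta[b]e^{i\theta x}$, is real analytic in $(\theta,b)\in(0,\frac12)\times\mathcal B$. Each $\gamma_n^2$ is real analytic on $\mathcal B$.
\item[(ii)] If $\beta_n\ne0$, the zeros of $\varepsilon\mapsto\gamma_n(\varepsilon\beta)$ have no accumulation point in $I_\beta$. Hence, for all but countably many $\varepsilon\in I_\beta$, all the gaps with $\beta_n\neq0$ are open simultaneously.
\item[(iii)] Let $r\in\{1,2,\dots,\infty\}$, and let $X$ be the space of real functions in $C^r(\T)$ with zero mean. There is a dense $G_\delta$ subset of $X$ whose elements $\beta$ satisfy
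\[
 \gamma_n(\varepsilon\beta)>0\qquad\text{for all }n\ge1\text{ and all }\varepsilon\in I_\beta\setminus\{0\}.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm1} is proved in Section \ref{sec-bands}, and Theorem \ref{thm2} in Section \ref{sec-gaps}.

\section{Band structure}\label{sec-bands}

Throughout this section $\tau=\pi/2H$.

\subsection{The flat bottom as a model}

When $w=1$, the exponents of Bloch waves are, modulo $\Z$, the roots of $k\tanh(Hk)=\lambda$. For $\lambda>0$ there is one real pair $\pm k_0$, and there are evanescent pairs $\pm i\kappa_j$ with $(2j-1)\tau<\kappa_j<2j\tau$, $j\ge1$. The lines $\Im k=\pm\tau$ separate the two families, and $\Delta(\lambda)=2\cos2\pi k_0$. Since $\kappa_1\to\tau$ as $\lambda\to+\infty$, the width of the strip in Theorem \ref{thm1}(i) cannot be increased. We now show that the same two lines separate the modes for every bottom.

\subsection{Separation of propagating and evanescent modes}

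The functions
\[
 \sigma(k)=k\tanh(Hk/2),\qquad c(k)=\frac{\cosh Hk}{1+\cosh Hk}
\]
are even and holomorphic for $|\Im k|<2\tau$, and $m=\sigma/c$. For $k$ in this strip, define
\[
 P(k,\lambda)=\sigma(D+k)-\lambda\,w\,c(D+k):\ H^1(\T)\to L^2(\T).
\]
Separation of variables shows that a harmonic function satisfying the first and third conditions in \eqref{wave} has the form
\[
 U=\sum_{j\in\Z}v_j\,e^{i(j+k)s}\,\frac{\cosh\big((j+k)(t+H)\big)}{1+\cosh H(j+k)} .
\]
The second condition then reads $P(k,\lambda)v=0$, where $v=\sum v_je^{ijs}$. Elements of the kernel of $P(k,\lambda)$ are smooth, since $\sigma(D+k)$ is elliptic of order one and $c(D+k)$ has order zero. Thus a Bloch wave with exponent $k$ exists if and only if $P(k,\lambda)$ is not injective.

\begin{lemma}\label{lem-key}
If $\lambda\in\R$ and $\Im k=\pm\tau$, then $P(k,\lambda)$ is injective.
\end{lemma}

\begin{proof}
Let $k=\theta\pm i\tau$ with $\theta$ real, and suppose that $P(k,\lambda)v=0$. Put $\psi=\tanh(H(D+k)/2)\,v$. Up to the factor $ie^{iks}$, this is the stream function on the surface. The symbol of this multiplier has no zeros, so it suffices to show that $\psi=0$.

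We have $c(k)=\coth(Hk)\tanh(Hk/2)$ and $\coth(a\pm i\pi/2)=\tanh a$. The equation therefore becomes
\begin{equation}\label{stream}
 \frac1w\,(D+\theta\pm i\tau)\psi=\lambda\tanh\big(H(D+\theta)\big)\psi .
\end{equation}
The operator on the right is self-adjoint on $L^2(\T,ds)$. Multiply \eqref{stream} by $\bar\psi$, integrate over $\T$, and take imaginary parts. Since
\[
 \Im\int_\T\frac1w\,(D\psi)\,\bar\psi\,ds=\frac12\int_\T\Big(\frac1w\Big)'|\psi|^2\,ds,
\]
we obtain
\[
 \int_\T\Big(\pm\frac\pi H-\frac{w'}{w}\Big)\frac{|\psi|^2}{2w}\,ds=0 .
\]
By \eqref{koebe} the factor in parentheses has a strict sign. Hence $\psi=0$.
\end{proof}

\subsection{The discriminant}

We count the exponents between the two lines by means of a determinant. Its construction is standard and is postponed to Section \ref{sec-det}.

\begin{proposition}\label{prop-det}
There is a holomorphic function $\mathcal D(k,\lambda)$, defined for $|\Im k|<\frac32\tau$ and $\lambda\in\C$, with the following properties.
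\begin{enumerate}
\item[(a)] $\mathcal D(k,\lambda)=0$ if and only if $P(k,\lambda)$ is not injective.
\item[(b)] $\mathcal D$ is even and $1$-periodic in $k$, and it is real for real $k$ and $\lambda$.
\item[(c)] For real $\theta$, the zeros of $\mathcal D(\theta,\cdot)$ are the eigenvalues of $G_\theta$, with order equal to the multiplicity.
\item[(d)] The zeros of $\mathcal D(\cdot,0)$ are the integers, and they are double.
\end{enumerate}
\end{proposition}

The map $k\mapsto\mu=2\cos2\pi k$ takes the strip $|\Im k|<a$ onto the interior $\mathcal E_a$ of an ellipse with major semi-axis $2\cosh2\pi a$. Its fibers are the sets $\pm k+\Z$. By (b),
\[
 \mathcal D(k,\lambda)=E(2\cos2\pi k,\lambda),
\]
where $E$ is holomorphic on $\mathcal E_{3\tau/2}\times\C$; the singularities at $\mu=\pm2$ are removable. Also $E(\bar\mu,\bar\lambda)=\overline{E(\mu,\lambda)}$.

By (d), the only zero of $E(\cdot,0)$ is $\mu=2$, and it is simple. By (a) and Lemma \ref{lem-key}, $E(\cdot,\lambda)$ has no zero on $\partial\mathcal E_\tau$ when $\lambda$ is real. This remains true for $\lambda$ in a connected complex neighborhood $\mathcal N$ of $\R$. The argument principle now shows that, for every $\lambda\in\mathcal N$, the function $E(\cdot,\lambda)$ has exactly one zero in $\mathcal E_\tau$, which is simple. We call it $\Delta(\lambda)$. It is holomorphic in $\lambda$ by the implicit function theorem, and real for real $\lambda$ by symmetry. Moreover,
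\begin{equation}\label{factor}
 E(\mu,\lambda)=\big(\mu-\Delta(\lambda)\big)E_1(\mu,\lambda),
\end{equation}
with $E_1$ holomorphic and without zeros on $\mathcal E_\tau\times\mathcal N$.

\subsection{Proof of Theorem \ref{thm1}}

By construction $\Delta(0)=2$ and $|\Delta|<2\cosh2\pi\tau$ on $\R$. Statement (i) follows from \eqref{factor}, Lemma \ref{lem-key}, and properties (a) and (c). The rest adapts the classical discussion of Hill's equation \cite{MW}.

By \eqref{factor} and (c), every $\lambda\in\mathcal N$ with $\Delta(\lambda)\in[-2,2]$ is an eigenvalue of some $G_\theta$, and so it is real and nonnegative. In particular $\Delta$ is not constant. Let $\lambda_0$ be such a point, and write
\[
 \Delta(\lambda)-\Delta(\lambda_0)=a(\lambda-\lambda_0)^\ell+\cdots,\qquad a\ne0 .
\]
For small real $\delta$, the equation $\Delta(\lambda)=\Delta(\lambda_0)+\delta$ has $\ell$ roots near $\lambda_0$. Their differences from $\lambda_0$ are asymptotic to the $\ell$th roots of $\delta/a$. All these roots must be real whenever $\Delta(\lambda_0)+\delta\in[-2,2]$. Hence $\ell\le2$. If $|\Delta(\lambda_0)|<2$, both signs of $\delta$ are allowed, and $\ell=1$.

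Thus $\Delta$ is strictly monotone on each component of the open set $O=\{\lambda\in\R:|\Delta(\lambda)|<2\}\subset(0,\infty)$. Fix $\theta\in(0,\frac12)$. The eigenvalues $\Lambda_n(\theta)$ lie in $O$, are simple by (i), and tend to infinity. Each component contains at most one of them, so every component is bounded. At its endpoints $|\Delta|=2$, so $\Delta$ maps it onto $(-2,2)$, and it contains exactly one of these eigenvalues. The components can therefore be listed in increasing order as $J_0,J_1,\dots$, and
\begin{equation}\label{band}
 \Lambda_n(\theta)=(\Delta|_{J_n})^{-1}(2\cos2\pi\theta),\qquad 0<\theta<\tfrac12 .
\end{equation}

Since $\Lambda_0(\theta)\to0$ as $\theta\to0$, the left endpoint of $J_0$ is $0$. There $\Delta=2$, so $\Delta$ decreases on $J_0$. Between $J_n$ and $J_{n+1}$ we have $|\Delta|\ge2$, so $\Delta$ keeps its sign. The direction of monotonicity therefore alternates, and $(-1)^n\Delta'<0$ on $J_n$. Differentiating \eqref{band} gives
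\[
 \Lambda_n'(\theta)=-\frac{4\pi\sin2\pi\theta}{\Delta'(\Lambda_n(\theta))},
\]
which proves (ii). By continuity, the endpoints of $J_n$ are $\Lambda_n(0)$ and $\Lambda_n(\frac12)$. This proves (iii).

An edge of an open gap is a simple eigenvalue, so $\Delta'\neq0$ there by (i), and $|\Lambda_n''|=8\pi^2/|\Delta'|$. At a closed gap $\ell=2$, and \eqref{band} gives one-sided slopes of modulus $2\pi|a|^{-1/2}$. This proves (iv).

Finally, $G$ is the direct integral of the operators $G_\theta$. It is therefore unitarily equivalent to the direct sum over $n$ of the operators of multiplication by $\Lambda_n$ on $L^2(-\frac12,\frac12)$; see \cite[\S XIII.16]{RS}. Each $\Lambda_n$ is even and maps $(0,\frac12)$ diffeomorphically onto $J_n$, and the $J_n$ are disjoint. Hence $G$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(O;\C^2)$, which proves (v). \qed

\section{Opening of spectral gaps}\label{sec-gaps}

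\subsection{Dependence on the bottom}

For $b\in\mathcal B$ put $d=h-b$, and write $\varphi(x,y)=e^{i\theta x}v(x,t)$ with $y=d(x)t$. Over one period, the form $\int|\nabla\varphi|^2+\int_{y=0}|\varphi|^2$ becomes
\[
 \mathfrak a_{\theta,b}[v]=\int_\T\int_{-1}^0\Big(\Big|v_x+i\theta v-\frac{td'}{d}v_t\Big|^2+\frac{|v_t|^2}{d^2}\Big)d\,dt\,dx+\int_\T|v(x,0)|^2dx .
\]
This form is bounded and coercive on the fixed space $V=H^1(\T\times(-1,0))$. The associated isomorphism $\mathcal A_{\theta,b}:V\to V^*$ is real analytic in $(\theta,b)\in\R\times\mathcal B$. If $\Gamma$ denotes the trace on $t=0$, then
\begin{equation}\label{resolvent}
 e^{-i\theta x}(G_\theta[b]+1)^{-1}e^{i\theta x}=\Gamma\mathcal A_{\theta,b}^{-1}\Gamma^* .
\end{equation}
This is the variational formula for the resolvent used in \cite{CNR13,LMS}. It shows that the eigenvalues are continuous in $b$, and that the Riesz projection of any isolated group of eigenvalues is analytic in $(\theta,b)$; see \cite{Ka}. Together with Theorem \ref{thm1}(ii), this gives the first assertion of Theorem \ref{thm2}(i).

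By \eqref{order}, the pair $\Lambda_{n-1}(\theta_n),\Lambda_n(\theta_n)$ is separated from the other eigenvalues of $G_{\theta_n}[b]$, for \emph{every} $b\in\mathcal B$. The operator $G_{\theta_n}[b]$ preserves real functions. Near any $b_0\in\mathcal B$, we may thus choose a real orthonormal basis $e_1(b),e_2(b)$ of the spectral subspace of this pair that depends analytically on $b$. The matrix $A(b)$ of $G_{\theta_n}[b]$ in this basis is real, symmetric and analytic, and
\begin{equation}\label{gapF}
 \gamma_n(b)=|F(b)|,\qquad F=(A_{11}-A_{22},\,2A_{12})\in\R^2 .
\end{equation}
Hence $\gamma_n^2$ is analytic, and Theorem \ref{thm2}(i) is proved.

Suppose now that $b_0$ is smooth and $\gamma_n(b_0)=0$, so that $A(b_0)=\lambda I$ with $\lambda>0$. Let $\varphi_1,\varphi_2$ be the potentials with traces $e_1(b_0),e_2(b_0)$. They are smooth up to the boundary. Let $p_i(x)$ be the derivative of $\varphi_i$ with respect to arclength along the bottom. Then Hadamard's formula holds:
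\begin{equation}\label{hadamard}
 dA_{ij}(b_0)[\beta]=-\int_0^{2\pi}\beta\,p_ip_j\,dx .
\end{equation}
To see this, differentiate \eqref{resolvent}. The derivatives of the basis cancel, because the basis is orthonormal and $A(b_0)$ is scalar. So the left side of \eqref{hadamard} is the derivative of $\int\nabla\varphi_i\cdot\nabla\varphi_j$ when the domain and the functions are transported by the vector field $Y=(0,-\beta y/d)$. For smooth $\beta$, the transport changes $\varphi_i$ at the rate $-Y\cdot\nabla\varphi_i$. This function vanishes on the surface, so it contributes nothing by Green's formula. The motion of the bottom contributes $-\int\beta\,\nabla\varphi_i\cdot\nabla\varphi_j\,dx$, and the gradients are tangential there. The formula extends to $\beta\in C^1$ by continuity.

At $b_0=0$ the potentials are multiples of $\cos(nx/2)\cosh(n(y+h)/2)$ and $\sin(nx/2)\cosh(n(y+h)/2)$. Formula \eqref{hadamard} then gives the first order expansion known from \cite{CNR13,CGLS,LMS},
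\[
 \gamma_n(\varepsilon\beta)=\tfrac12n^2\sech^2(nh/2)\,|\beta_n|\,|\varepsilon|+\mathcal O(\varepsilon^2).
\]
If $\beta_n\ne0$, the analytic function $\varepsilon\mapsto\gamma_n(\varepsilon\beta)^2$ is therefore not identically zero on the interval $I_\beta$. This proves Theorem \ref{thm2}(ii).

\subsection{Generic profiles}

For Hill's operator, the generic opening of all gaps is due to Simon \cite{Si76}. To treat all amplitudes at once, we verify that closing a gap is a condition of codimension two, as the rule of von Neumann and Wigner predicts. Unique continuation from the bottom is used in a similar way in \cite{HP}.

\begin{lemma}\label{lem-trans}
Let $b_0\in\mathcal B$ be smooth, with $\gamma_n(b_0)=0$. Then $dF(b_0)$ maps the real trigonometric polynomials of zero mean onto $\R^2$.
\end{lemma}

\begin{proof}
If not, \eqref{hadamard} gives real numbers $(\alpha_1,\alpha_2)\ne(0,0)$ such that
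\[
 \alpha_1(p_1^2-p_2^2)+2\alpha_2\,p_1p_2
\]
is constant in $x$. This quadratic form is indefinite, so it factors as $p\,\tilde p$, where $p$ and $\tilde p$ are the tangential derivatives of two nonzero real combinations $\varphi,\tilde\varphi$ of $\varphi_1,\varphi_2$. Since $\varphi$ is $4\pi$-periodic along the bottom, $p$ has a zero. Hence $p\,\tilde p\equiv0$, and one of the factors, say $p$, vanishes on an interval. The holomorphic function $\varphi_x-i\varphi_y$ then vanishes on an arc of the bottom, and so it vanishes identically. Thus $\varphi$ is constant, which contradicts $\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(iii)]
For $n,j\ge1$ and $\beta\in X$, let $K_{n,j}(\beta)$ be the compact set of all $\varepsilon$ such that
\[
 1/j\le|\varepsilon|\le j,\qquad \max(\varepsilon\beta)\le h-1/j,\qquad \gamma_n(\varepsilon\beta)=0 .
\]
These conditions are closed in $(\varepsilon,\beta)$. So any open set containing $K_{n,j}(\beta_0)$ also contains $K_{n,j}(\beta)$ for $\beta$ near $\beta_0$. In particular $\mathcal U_{n,j}=\{\beta:K_{n,j}(\beta)=\emptyset\}$ is open. By Baire's theorem, it suffices to prove that it is dense.

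Let $\beta_0\in X$ be smooth, and suppose that $K=K_{n,j}(\beta_0)$ is not empty. For each $\varepsilon_0\in K$, Lemma \ref{lem-trans} gives two trigonometric polynomials in $X$ whose images under $dF(\varepsilon_0\beta_0)$ span $\R^2$. The same two work at all bottoms near $\varepsilon_0\beta_0$. Cover $K$ by finitely many of the resulting intervals, and let $X_0$ be the span of the finitely many polynomials involved. Since $0\notin K$, the locally defined maps $(\varepsilon,v)\mapsto F(\varepsilon(\beta_0+v))$ are submersions near $K\times\{0\}$ in $\R\times X_0$. By \eqref{gapF}, the set
\[
 \{(\varepsilon,v):\ \gamma_n(\varepsilon(\beta_0+v))=0\}
\]
is therefore, in a neighborhood of $K\times\{0\}$, a manifold of dimension $\dim X_0-1$. The projection of this manifold to $X_0$ has measure zero. For small $v$, the set $K_{n,j}(\beta_0+v)\times\{v\}$ lies in that neighborhood. Hence $\beta_0+v\in\mathcal U_{n,j}$ for almost every small $v\in X_0$. Smooth functions are dense in $X$, so the proof is complete.
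\end{proof}

\subsection{Examples}

The following family has infinitely many open gaps at every amplitude. It also shows that Theorem \ref{thm2}(iii) does not extend to all profiles of minimal period $2\pi$. The mechanism resembles the coexistence of periodic solutions for Ince's equation \cite{MW}.

\begin{proposition}
Let $p>0$ and $R>1+p$. For the bottom
\[
 y=-\log\Big(p\cos x+\sqrt{R^2-p^2\sin^2x}\,\Big),
\]
every odd gap is open and every even gap is closed.
\end{proposition}

\begin{proof}
The map $z\mapsto e^{iz}$ takes the layer onto the region between the unit circle and the circle of centre $p$ and radius $R$. This region is the image of a concentric annulus under a real M\"obius map preserving the unit disc. Thus, for some real $\alpha$ with $0<|\alpha|<1$,
\[
 e^{iZ(\zeta)}=\frac{e^{i\zeta}+\alpha}{1+\alpha e^{i\zeta}},\qquad
 \frac1{w(s)}=\frac{1+\alpha^2+2\alpha\cos s}{1-\alpha^2}=:a_0+2a_1\cos s .
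\]
Let $u=\sum u_je^{ijs}\in H^1(\T)$, and set $v_j=m(j+\theta)u_j$, so that $(v_j)\in\ell^2$. The equation $w^{-1}m(D+\theta)u=\lambda u$ reads
\begin{equation}\label{jacobi}
 a_1(v_{j-1}+v_{j+1})+a_0v_j=\lambda u_j,\qquad j\in\Z .
\end{equation}

For $\theta=\frac12$ we have $u_j=v_j/m(j+\frac12)$, so \eqref{jacobi} is a three-term recurrence for $v_j$ with $a_1\neq0$. The Wronskian $v_j\tilde v_{j+1}-v_{j+1}\tilde v_j$ of two solutions in $\ell^2$ is constant and tends to zero. Hence every eigenvalue is simple, and the odd gaps are open.

For $\theta=0$ we have $v_0=0$. If $\lambda>0$, the equation with $j=0$ only determines $u_0$. The equations with $j>0$ and those with $j<0$ form two uncoupled systems, which are exchanged by $j\mapsto-j$. Every positive eigenvalue therefore has even multiplicity, and the even gaps are closed.
\end{proof}

With $p=\varepsilon R$ and $\log R=h+\varepsilon^2/2$, this bottom is $y=-h-\varepsilon\cos x+\mathcal O(\varepsilon^3)$. This accounts for the cancellation found in \cite{CGLS}, where the second gap of a sinusoidal bottom does not open at order $\varepsilon^2$.

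\section{A closed basin}\label{sec-slosh}

When the crests of the bottom reach the surface, the layer breaks up into separate basins, and one is led to the sloshing problem. Its eigenvalues have been conjectured to be simple in two dimensions \cite{KKM,GP}. Simplicity is known for large eigenvalues of certain domains \cite{LPPS}, and for generic domains \cite{GMP}. The idea of Lemma \ref{lem-key} gives the following result.

\begin{theorem}
Let $W\subset\{y<0\}$ be a bounded, simply connected Lipschitz domain, and let $S\subset\partial W$ be an open interval of the line $\{y=0\}$. Then every eigenvalue of the problem
\[
 \varphi_{xx}+\varphi_{yy}=0\ \text{ in }W,\qquad \varphi_y=\lambda\varphi\ \text{ on }S,\qquad \partial_n\varphi=0\ \text{ on }\partial W\setminus S,
\]
with $\varphi\in H^1(W)$, is simple.
\end{theorem}

\begin{proof}
Let $Z$ now map the lower half-plane conformally onto $W$, with $(0,\infty)$ corresponding to $S$, and put $\rho=Z'>0$ on $(0,\infty)$. By reflection, $Z$ extends to a bounded univalent function on $\C\setminus(-\infty,0]$. For $s>0$, apply \eqref{bieb} to $u\mapsto Z\big(s(1+u)^2/(1-u)^2\big)$. This gives $|1+s\rho'/\rho|<1$, so
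\[
 \rho'<0\qquad\text{on }(0,\infty).
\]
A conformal map of the disc onto a Lipschitz domain is H\"older continuous up to the boundary \cite[\S5.2]{Po}. Hence there is $\alpha\in(0,1)$ with $\int_s^\infty\rho\le Cs^{-\alpha}$ for $s\ge1$. Since $\rho$ decreases, it follows that $\rho(s)\le Cs^{-1-\alpha}$ for $s\ge2$.

The eigenvalue $0$ is simple, so let $\varphi$ be a real eigenfunction with $\lambda>0$. Let $u$ be the trace of $U=\varphi\circ Z$ on $\R$. Then $\int_0^\infty\rho u^2<\infty$ and $\int_0^\infty\rho u=0$. Put
\[
 \psi(s)=\lambda\int_s^\infty\rho u\quad(s>0),\qquad \psi(s)=0\quad(s\le0).
\]
This function is bounded and continuous, and it is $\mathcal O(s^{-\alpha/2})$ at infinity by the Cauchy--Schwarz inequality. So $\psi\in L^p(\R)$ for a fixed $p>2/\alpha$.

By the weak form of the boundary conditions and the Cauchy--Riemann equations, $\psi$ is the trace of a harmonic conjugate of $U$. This conjugate has finite Dirichlet integral, so it is the Poisson integral of $\psi$. Therefore
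\[
 u=\kappa(\varphi)+\mathcal H\psi,
\]
where $\mathcal H$ is the Hilbert transform, with the appropriate sign, and the constant $\kappa(\varphi)$ depends linearly on $\varphi$. It suffices to show that $\kappa(\varphi)=0$ implies $\varphi=0$.

If $\kappa(\varphi)=0$, then $u\in L^p$ by the theorem of M.~Riesz. H\"older's inequality gives $\psi=\mathcal O(s^{-\alpha-1/p})$. Hence $\psi$ and $u$ belong to $L^q$ whenever $1<q<\infty$ and $1/q<1/p+\alpha$. After finitely many such steps we reach $u,\psi\in L^2$. Since $\mathcal H$ is antisymmetric, $\int_0^\infty u\psi=0$. Since $\rho$ decreases,
\[
 \frac{\psi(s)^2}{\rho(s)}\le\lambda^2\|u\|_{L^2}^2\int_s^\infty\rho\ \longrightarrow\ 0\qquad\text{as }s\to\infty .
\]
Now integrate the identity $(\psi^2/\rho)'=(1/\rho)'\psi^2-2\lambda u\psi$ over $(\delta,L)$, to get
\[
 \int_\delta^L\Big(\frac1\rho\Big)'\psi^2\le\frac{\psi(L)^2}{\rho(L)}+2\lambda\int_\delta^Lu\psi .
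\]
The right side tends to zero as $\delta\to0$ and $L\to\infty$, while $(1/\rho)'>0$. Hence $\psi=0$, so $u=0$ and $\varphi=0$.
\end{proof}

Monotonicity of a coefficient plays a similar role in the uniqueness theorem of Frank, Lenzmann and Silvestre for the fractional Laplacian \cite{FLS}.

\section{Proof of Proposition \ref{prop-det}}\label{sec-det}

We recall the properties of the regularized determinant of a Hilbert--Schmidt operator $K$; see \cite[Chapter 9]{Si05}. It is given by $\det_2(I-K)=\prod(1-\nu_j)e^{\nu_j}$, where the $\nu_j$ are the eigenvalues of $K$ with algebraic multiplicity. It is holomorphic in $K$, and it vanishes exactly when $1$ is an eigenvalue. If $A$ is bounded and $B$ is Hilbert--Schmidt, then $\det_2(I-AB)=\det_2(I-BA)$. If both are Hilbert--Schmidt, then
\begin{equation}\label{product}
 {\det}_2\big((I-A)(I-B)\big)={\det}_2(I-A)\,{\det}_2(I-B)\,e^{-\tr AB}.
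\end{equation}

On the strip $|\Im k|\le\frac32\tau$, the function $c$ is bounded and $\sigma(k)=|\Re k|+\mathcal O(1)$. Fix $M>0$ such that $\Re\sigma(k)+M\ge1+|\Re k|$ on this strip. Then $R_k=(\sigma(D+k)+M)^{-1}$ is an isomorphism from $L^2(\T)$ onto $H^1(\T)$. It is Hilbert--Schmidt on $L^2(\T)$, and holomorphic in $k$ in that norm. Define
\[
 K(k,\lambda)=\big(M+\lambda\,w\,c(D+k)\big)R_k,\qquad \mathcal D(k,\lambda)={\det}_2\big(I-K(k,\lambda)\big).
\]
Since $I-K(k,\lambda)=P(k,\lambda)R_k$, property (a) holds.

We have $K(k+1,\lambda)=e^{-is}K(k,\lambda)e^{is}$, so $\mathcal D$ is periodic in $k$. Let $k$ and $\lambda$ be real. Then $C_k=c(D+k)$ is self-adjoint and invertible, and it commutes with $R_k$. Consequently
\[
 K=(MC_k^{-1}+\lambda w)\,(C_kR_k),\qquad K^*=(C_kR_k)\,(MC_k^{-1}+\lambda w),
\]
which shows that $\mathcal D(k,\lambda)$ is real. Complex conjugation of functions turns $K(k,\lambda)$ into $K(-k,\lambda)$, because $\sigma$ and $c$ are even. Hence $\mathcal D(-k,\lambda)=\overline{\mathcal D(k,\lambda)}=\mathcal D(k,\lambda)$. Evenness extends to complex $k$ and $\lambda$ by analytic continuation, and (b) is proved.

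For real $\theta$ we have $P(\theta,\lambda)=(m(D+\theta)-\lambda w)C_\theta$. The operator $B=w\,(m(D+\theta)+w)^{-1}$ is Hilbert--Schmidt, and it is similar to $(G_\theta+1)^{-1}$ by Proposition \ref{prop-conf}. Moreover
\[
 I-K(\theta,\lambda)=\big(I-(\lambda+1)B\big)\big(I-K(\theta,-1)\big),
\]
and the last factor is invertible. By \eqref{product}, $\mathcal D(\theta,\lambda)$ is the product of an entire function of $\lambda$ without zeros and
\[
 \prod_{n\ge0}\Big(1-\frac{\lambda+1}{\Lambda_n(\theta)+1}\Big)\exp\Big(\frac{\lambda+1}{\Lambda_n(\theta)+1}\Big).
\]
This proves (c). Finally $K(k,0)=MR_k$ is diagonal in the Fourier basis, so
\[
 \mathcal D(k,0)=\prod_{j\in\Z}\frac{\sigma(j+k)}{\sigma(j+k)+M}\,\exp\Big(\frac{M}{\sigma(j+k)+M}\Big).
\]
The only zero of $\sigma$ in the strip is a double zero at the origin. This proves (d). \qed

\begin{thebibliography}{99}

\bibitem{CNR13} V.~Chiad\`o Piat, S.~A.~Nazarov and K.~Ruotsalainen, \emph{Spectral gaps for water waves above a corrugated bottom}, Proc. R. Soc. A 469 (2013), 20120545.

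\bibitem{CNR18} V.~Chiad\`o Piat, S.~A.~Nazarov and K.~Ruotsalainen, \emph{Spectral gaps and non-Bragg resonances in a water channel}, Rend. Lincei Mat. Appl. 29 (2018), 321--342.

\bibitem{CV} A.~Constantin and E.~Varvaruca, \emph{Steady periodic water waves with constant vorticity: regularity and local bifurcation}, Arch. Ration. Mech. Anal. 199 (2011), 33--67.

\bibitem{CGLS} W.~Craig, M.~Gazeau, C.~Lacave and C.~Sulem, \emph{Bloch theory and spectral gaps for linearized water waves}, SIAM J. Math. Anal. 50 (2018); arXiv:1706.07417.

\bibitem{Du} P.~L.~Duren, \emph{Univalent Functions}, Springer, 1983.

\bibitem{FLS} R.~L.~Frank, E.~Lenzmann and L.~Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{GMP} M.~Ghimenti, A.~M.~Micheletti and A.~Pistoia, \emph{On the simplicity of the sloshing eigenvalues}, arXiv:2603.09857.

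\bibitem{GP} A.~Girouard and I.~Polterovich, \emph{Spectral geometry of the Steklov problem}, J. Spectr. Theory 7 (2017), 321--359.

\bibitem{HP} E.~Haus and S.~Pasquali, \emph{Controllability for 2D water waves: effects of bottom topography and constant vorticity}, arXiv:2609.09014.

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem{KKM} V.~Kozlov, N.~Kuznetsov and O.~Motygin, \emph{On the two-dimensional sloshing problem}, Proc. R. Soc. A 460 (2004), 2587--2603.

\bibitem{Ku} N.~Kuznetsov, \emph{Uniqueness in the water-wave problem for bodies intersecting the free surface at arbitrary angles}, C. R. M\'ecanique 332 (2004), 73--78.

\bibitem{KMV} N.~Kuznetsov, V.~Maz'ya and B.~Vainberg, \emph{Linear Water Waves}, Cambridge University Press, 2002.

\bibitem{LMS} C.~Lacave, M.~M\'enard and C.~Sulem, \emph{Bloch--Floquet band gaps for water waves over a periodic bottom}, EMS Surv. Math. Sci. (2025), doi:10.4171/EMSS/93; arXiv:2403.00114.

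\bibitem{LPPS} M.~Levitin, L.~Parnovski, I.~Polterovich and D.~A.~Sher, \emph{Sloshing, Steklov and corners: asymptotics of sloshing eigenvalues}, J. Anal. Math. 146 (2022), 65--125.

\bibitem{MW} W.~Magnus and S.~Winkler, \emph{Hill's Equation}, Interscience, 1966.

\bibitem{Po} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.

\bibitem{Ru} V.~P.~Ruban, \emph{Water waves over a strongly undulating bottom}, Phys. Rev. E 70 (2004), 066302.

\bibitem{Si76} B.~Simon, \emph{On the genericity of nonvanishing instability intervals in Hill's equation}, Ann. Inst. H. Poincar\'e A 24 (1976), 91--93.

\bibitem{Si05} B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem{Th} L.~E.~Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973), 335--343.

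\bibitem{YH} J.~Yu and L.~N.~Howard, \emph{Exact Floquet theory for waves over arbitrary periodic topographies}, J. Fluid Mech. 712 (2012), 451--470.

\end{thebibliography}

\end{document}
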